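# The Infinite-Message Limit of Two-Terminal Interactive Source Coding Has No Single-Letter Characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two terminals observe the components of a discrete memoryless source and exchange messages in order to compute a function of both components. For each finite number of messages, the minimum sum-rate has a single-letter formula. Ma and Ishwar characterized its infinite-message limit as a functional on a whole family of source pmfs. They asked whether the limit can be characterized for a single pmf, and whether one can test if finitely many messages reach it. Both questions are answered here in the negative. For one fixed function on fixed finite alphabets, the limit is given by no formula involving finitely many auxiliary random variables of bounded cardinality. Given a rational pmf of full support, it is undecidable whether the limit equals a given number, and undecidable whether finitely many messages reach it. When finitely many suffice, their number has no computable bound. The same conclusions are obtained for the sum-rate-distortion function of independent sources. Analogous ones hold for the information complexity of a total Boolean function, a quantity known to be computable to any prescribed accuracy.

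## I. Introduction

We consider the two-terminal interactive function computation problem of Ma and Ishwar [1], [2]. Terminals $A$ and $B$ observe $n$ iid samples of the respective components of a finite source $(X,Y)\sim p$. They exchange $t$ messages in alternation, after which $B$ must produce $f(X,Y)$ for every sample, with vanishing probability of block error. The least total rate $R_{sum,t}(p)$ is nonincreasing in $t$. Its limit $R_{sum,\infty}(p)$ is the cost of computing $f$ when interaction is unrestricted.

The known formula for $R_{sum,t}$ has $t$ auxiliary random variables, so it gives no finite formula for the limit. The main theorem of [1] describes the limit instead through the least separately concave functional that majorizes a given one. That description involves infinitely many source pmfs at once. The concluding section of [1] leaves open, first of all, the following questions.

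1. Is there a limit-free characterization for one given pmf?
2. Is there a test of whether finitely many messages reach the limit at a given pmf, and can their number be estimated?

This paper shows that no finite formula, test or computable estimate exists.

### A. Contributions

We construct one function $f$ and a curve of full-support pmfs $p_\theta$, $0<\theta\le1$. Along this curve, $R_{sum,\infty}$ meets an explicit lower bound exactly at $\theta=1,\frac12,\frac14,\ldots$. Two single-letter expressions can agree only on a finite union of points and intervals. Hence $R_{sum,\infty}$ is not single-letter, whatever the number of auxiliary variables, their cardinality bounds, or the alternation of minima and maxima. The optimization over functionals in [1] therefore cannot be replaced by a finite-dimensional one of this kind.

For the same $f$, we reduce the halting problem both to determining the exact value of the limit and to deciding whether finitely many messages attain it.

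The main step is a realization lemma. Given any finite rational set of target points, it produces a lossless computation problem that meets an explicit lower bound only if the terminals can steer their posteriors to those targets. The function is always a list of products $K_j+S_jT_j$ in a finite field. The targets are encoded in weak side information.

### B. Related work

The finite-message theory is due to Kaspi [3], Orlitsky and Roche [4], and Ma and Ishwar [2]. The limit also appears in communication complexity as *information complexity* [5]. For the AND function it has a closed form [1], [6], and there are pmfs at which no finite number of messages attains it [6]. Braverman and Schneider [7] proved that the information complexity of a Boolean function can be approximated to any accuracy. Our results concern exact values and are consistent with theirs.

Körner [8] raised the problem of making single-letterization precise enough to admit impossibility proofs. Agarwal [9] gave such a proof for channels with memory, starting from the uncomputability of their capacity. That route is closed for a quantity that can be approximated. Li showed that very general formulas exist once auxiliary alphabets are unbounded [10], and that network coding is undecidable [11].

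Several of our tools are borrowed. Bi-martingales are due to Aumann and Hart [12]. The four-step cycle in Appendix B is modeled on the four-point configuration of [12] and Tartar [13], and the gluing argument there follows Kirchheim [14]. Encoding Post's problem in matrices is standard in the theory of probabilistic automata [15].

Basu, Khorasgani, Maji and Nguyen related such geometry to secure computation [16]. In [17] they state that certain lamination hulls are semi-algebraic, and they derive a decision procedure. Lemmas 1 and 2 below imply that no such procedure can cover the hulls of all finite subsets of $\mathbb R^m\times\mathbb R$. We do not use [17].

### C. Paper organization and notation

Section II formulates the problem. Section III states the main theorem and derives it from three lemmas. The realization lemma is proved in Section IV and the other two in the appendices. Section V treats Boolean functions, and Section VI the rate-distortion problem.

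Logarithms are binary unless written $\ln$. We write $V_i^j=(V_i,\ldots,V_j)$ and $V^j=V_1^j$. A function of two vector arguments is *biconvex* (*biaffine*) if it is convex (affine) in each argument separately.

## II. Interactive function computation problem

Finite-valued random variables $U=(U_1,\ldots,U_t)$ form a *protocol* if $U_i-(X,U^{i-1})-Y$ is a Markov chain for odd $i$ and $U_i-(Y,U^{i-1})-X$ is one for even $i$. In that case

$$p(u|x,y)=\phi_u(x)\chi_u(y) \tag{1}$$

for some nonnegative $\phi_u,\chi_u$. The *rate reduction* of $U$ is

$$\rho(U):=H(X|Y,U)+H(Y|X,U).$$

**Fact 1** ([2]; [1, Secs. II and III-A]). *We have*

$$R_{sum,t}(p)=H(X|Y)+H(Y|X)-\max_U\rho(U),$$

*where $U$ ranges over the $t$-message protocols with $H(f(X,Y)|Y,U)=0$. The maximum is attained on alphabets whose sizes are bounded in terms of $t$, $|\mathcal X|$ and $|\mathcal Y|$.*

The first question of [1] is informal. We give it the following meaning.

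**Definition 1.** A real function of finitely many real variables, such as a pmf on fixed alphabets, is *single-letter* if its graph is defined by a finite formula. The formula may use real variables and constants, $+$, $\times$, $\exp$, $<$, Boolean connectives, and quantifiers over real variables.

This class contains all entropies. It allows Markov constraints, and infima and suprema over auxiliary variables with alphabets of any fixed size. It also contains every $n$-letter version of such an expression for fixed $n$. In particular, each $R_{sum,t}$ is single-letter.

**Fact 2** (Wilkie [18]). *A subset of $\mathbb R$ defined by such a formula is a finite union of points and intervals.*

## III. Non-existence of a characterization of $R_{sum,\infty}$

### A. Main result

**Theorem 1.** *There are finite alphabets and a function $f$ with the following properties. All pmfs below have full support.*

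*(i) $R_{sum,\infty}$ is not single-letter. Specifically, there are pmfs $p_\theta$, $0<\theta\le1$, with entries polynomial in $\theta$, and a single-letter function $R^*(\theta)$, such that*

$$R_{sum,\infty}(p_\theta)\ge R^*(\theta),\quad\text{with equality iff }\theta\in\{1,\tfrac12,\tfrac14,\ldots\}.$$

*(ii) No algorithm decides, given a rational pmf $p$ and positive rationals $c,c'$, whether $R_{sum,\infty}(p)=c\log c'$. The same holds with $\le$ in place of $=$.*

*(iii) No algorithm decides, given a rational pmf $p$, whether $R_{sum,t}(p)=R_{sum,\infty}(p)$ for some finite $t$. No computable function of $p$ bounds the least such $t$ whenever it exists.*

The proof passes from machines to matrices, from matrices to geometry, and from geometry to sources.

### B. Linear systems

A *system* consists of rational $d\times d$ matrices $M_1,M_2$ and nonempty rational polytopes $E\subseteq G\subseteq[-1,1]^d$ with $M_iE\subseteq E$. For a word $\omega=\omega_1\cdots\omega_n$, put $M_\omega=M_{\omega_n}\cdots M_{\omega_1}$. A vector $z$ is *safe* if $M_\omega z\in G$ for every word $\omega$, including the empty one. It is *$n$-absorbed* if $M_\omega z\in E$ for every word of length $n$.

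**Lemma 1.** *There is one system with the following three families of vectors in $[-1,1]^d$.*

*(i) Vectors $z_\theta$, $0<\theta\le1$, polynomial in $\theta$, such that $z_\theta$ is safe iff $\theta\in\{1,\frac12,\frac14,\ldots\}$.*

*(ii) Rational vectors $z_e$, computable from a Turing machine $e$, such that $z_e$ is safe iff $e$ does not halt.*

*(iii) Safe rational vectors $z'_e$, computable from $e$, such that $z'_e$ is $n$-absorbed for some $n$ iff $e$ halts.*

The proof is in Appendix A.

### C. Splitting processes

Consider points $w=(a,v)\in\mathbb R^m\times\mathbb R$. A *splitting process* of length $t$ is a martingale of such points on a finite tree of depth $t$. At each node, either all children share its $v$ (a move of $A$) or all share its $a$ (a move of $B$). Trivial moves are allowed.

Let $\mathcal P$ be a finite subset of the cube $\mathcal C=[-2,2]^{m+1}$. We use three notions of reaching $\mathcal P$.

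- $\mathcal H_t$ is the set of starting points of processes of length $t$ that end in $\mathcal P$.
- $w$ is *approachable* if, for every $\epsilon>0$, some process in $\mathcal C$ starts at $w$ and ends in $\mathcal P$ with probability at least $1-\epsilon$.
- $\mathcal H$ is the set of $w$ with $\psi(w)\le\max_{\mathcal P}\psi$ for every continuous biconvex $\psi$ on $\mathbb R^m\times\mathbb R$.

The set $\mathcal H$ is compact. By Jensen's inequality, $\mathcal P=\mathcal H_0\subseteq\mathcal H_1\subseteq\cdots\subseteq\mathcal H$.

**Lemma 2.** *For every system there are a finite rational set $\mathcal P\subset\mathcal C$ and a rational linear map $w:[-1,1]^d\to\mathcal C$ such that:*

*(i) If $z$ is safe, then $w(z)$ is approachable. If $z$ is also $n$-absorbed, then $w(z)\in\mathcal H_t$ for some $t$.*

*(ii) If $w(z)\in\mathcal H$, then $z$ is safe.*

*(iii) If $w(z)\in\mathcal H_t$, then $z$ is $t$-absorbed.*

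The proof is in Appendix B. The idea is that $B$ splits the process into two branches. In branch $i$ the terminals are forced around a cycle that returns to $w(M_iz)$.

### D. Realization by sources

**Lemma 3.** *For every nonempty finite rational set $\mathcal P\subset\mathcal C$ there are a function $f$, full-support pmfs $p_w$ for $w\in\mathcal C$, and a single-letter function $R^*(w)$ such that:*

*(i) $p_w$ is biaffine in $w$ with rational coefficients. For rational $w$, one can compute positive rationals $c,c'$ with $R^*(w)=c\log c'$.*

*(ii) $R_{sum,\infty}(p_w)\ge R^*(w)$. Equality holds if $w$ is approachable, and only if $w\in\mathcal H$.*

*(iii) If $R_{sum,t}(p_w)=R^*(w)$, then $w\in\mathcal H_t$. If $w\in\mathcal H_t$, then $R_{sum,t'}(p_w)=R^*(w)$ for some finite $t'$.*

The proof occupies Section IV.

*Proof of Theorem 1.* Apply Lemmas 2 and 3 to the system of Lemma 1. For $z\in[-1,1]^d$ they give

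$$R_{sum,\infty}(p_{w(z)})=R^*(w(z))\iff z\text{ is safe}. \tag{2}$$

Take $z=z_\theta$. If $R_{sum,\infty}$ were single-letter, then (2) would define the set $\{1,\frac12,\frac14,\ldots\}$, contrary to Fact 2. This proves (i). Taking $z=z_e$ proves (ii).

Now take $z=z'_e$ and $p=p_{w(z)}$. Since $z$ is safe, the limit equals $R^*(w(z))$. If $t$ messages attain it, then $w(z)\in\mathcal H_t$, so $z$ is $t$-absorbed and $e$ halts. If $e$ halts, then $w(z)$ lies in some $\mathcal H_t$, and finitely many messages attain the limit.

Finally, suppose that a computable $t(p)$ bounded the least sufficient number of messages. Then $e$ would halt iff $z$ is $t(p)$-absorbed, which is a finite check. ∎

## IV. Construction of the sources

In the problem below, the terminals must disclose one of two symbols $S_j,T_j$ for each index $j$. Because of side information, the price of $S_j$ is linear in the posterior of a variable $Y_0$. The price of $T_j$ is linear in the posterior of a variable $X_0$. The cheapest choice is a piecewise linear function of these posteriors. We arrange for it to be tangent to their entropy exactly at the targets.

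### A. The function and the pmfs

**Targets.** Let $L=|\mathcal P|$ and $k=2L-1$. List $\mathcal P$ twice, as $(a^{(j)},v^{(j)})$ for $1\le j\le2L$, so that $j$ and $2L+1-j$ name the same point. For small rationals $\eta,\eta'>0$, define the pmfs

$$\alpha(a)=\Big(\tfrac1{m+1}+\eta a_1,\ \ldots,\ \tfrac1{m+1}+\eta a_m,\ \tfrac1{m+1}-\eta\textstyle\sum_ia_i\Big),\qquad\beta(v)=\big(\tfrac12+\eta v,\ \tfrac12-\eta v\big),$$

$$\gamma_j=\mathrm{Ber}\big(\tfrac12+\eta'(j-L-\tfrac12)\big),\qquad\alpha_j=\alpha(a^{(j)})\otimes\gamma_j,\qquad\beta_j=\beta(v^{(j)}).$$

Put $\Lambda_j(x,y)=\log\alpha_j(x)+\log\beta_j(y)$, and fix a rational $\kappa\in(\frac{1300}{1301},1)$. Choose first $\eta'$ and then $\eta$ so small that these pmfs are positive on $\mathcal C$ and the following hold.

- (C1) For all $x,y$, the sequence $j\mapsto\Lambda_j(x,y)$ is concave.
- (C2) For $j\le k$, the numbers $\kappa\alpha_{j+1}(x)/\alpha_j(x)$ and $\kappa\beta_j(y)/\beta_{j+1}(y)$ lie in $[\frac{1300}{1301},1]$.

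Condition (C1) can be met because $\log\gamma_j$ is strictly concave in $j$ at both letters, while the other terms become constant as $\eta\to0$.

**Noise.** For each number $r$ in (C2) we construct a rational pmf $q$ on $\mathbb Z_Q$ with

$$H(q)=\log(rQ),\qquad|\ln(Qq)|\le\tfrac1{20}. \tag{3}$$

Let $\lambda=26/25$ and $\mu=650(1/r-1)\le1/2$. Let $q$ take the values $\lambda/(rQ)$, $1/(\lambda rQ)$ and $1/(rQ)$ on $\mu rQ/\lambda$, $\mu rQ\lambda$ and $(1-2\mu)rQ$ points, respectively. Choose one $Q\ge2$ that makes all these counts integers. Since $\lambda+\lambda^{-1}-2=1/650$, the counts sum to $Q$. The three levels carry masses $\mu$, $\mu$ and $1-2\mu$, and (3) follows.

Call the resulting pmfs $q_{j,x}$ and $q'_{j,y}$, for the first and second family in (C2). Call their entropies $h_j(x)$ and $h'_j(y)$. Then

$$h_j(x)-h'_j(y)=\Lambda_{j+1}(x,y)-\Lambda_j(x,y). \tag{4}$$

**Sources.** Let $\mathbb F$ be a prime field with at least $Q$ elements, and identify $\mathbb Z_Q$ with the subset $\{0,\ldots,Q-1\}$ of $\mathbb F$. For $w=(a,v)$, take independent variables

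$$X_0\sim\alpha(a)\otimes\mathrm{Ber}(\tfrac12),\quad Y_0\sim\beta(v),\quad S,T\text{ uniform on }\mathbb Z_Q^k,\quad K\text{ uniform on }\mathbb F^k.$$

Given these, draw the differences $\hat T_j-T_j\sim q_{j,X_0}$ and $\hat S_j-S_j\sim q'_{j,Y_0}$ independently, with arithmetic modulo $Q$. Set

$$X=(X_0,S,\hat T,K),\qquad Y=(Y_0,T,\hat S),\qquad f(X,Y)=(K_j+S_jT_j)_{j=1}^k\in\mathbb F^k.$$

This defines $p_w$, which has full support. Abbreviate $h_j=h_j(X_0)$, $h'_j=h'_j(Y_0)$ and $\Lambda_j=\Lambda_j(X_0,Y_0)$. Define

$$\rho^*=\mathbb E\Big[\sum_{j=1}^k(h_j+2h'_j)-\Lambda_1\Big],\qquad R^*(w)=H(X|Y)+H(Y|X)-\rho^*.$$

For rational $w$, the number $R^*(w)$ is a computable rational combination of logarithms of positive rationals. This gives part (i) of Lemma 3.

### B. Converse

We need one inequality for weakly correlated pairs. It is proved in Appendix C.

**Lemma 4.** *Let $q$ be a pmf on $\mathbb Z_Q$ with $|\ln(Qq)|\le1/20$. Let $(S,\hat S)$ have a pmf proportional to $q(\hat s-s)F(s)F'(\hat s)$, where $F,F'\ge0$. Then*

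$$H(S|\hat S)+H(\hat S|S)\le\mathbb E[-\log q(\hat S-S)]+H(q).$$

Let $U$ be a $t$-message protocol with $H(Z|Y,U)=0$, where $Z=f(X,Y)$.

**Step 1: What must be disclosed.** By (1) and full support, the support of $(X,Y)$ given $U=u$ is a product set. On it, $f$ depends only on $y$. Comparing two points of each factor gives

$$(s_j-s'_j)(t_j-t'_j)=0\quad\text{in }\mathbb F.$$

So for each $j$, either $S_j$ or $T_j$ is constant on this set. Let $J=J(U)$ be the set of $j$ for which $S_j$ is constant. Then $T_j$ is constant for $j\notin J$.

**Step 2: Splitting the rate reduction.** Put $V=(S,T,Z,U)$. Given $(S,T)$, each of $K$ and $Z$ determines the other. The chain rule gives

$$H(X|Y,U)=H(X|Y,Z,U)\le H(S|Y,Z,U)+H(X_0|V)+H(\hat T|X_0,V),$$

$$H(Y|X,U)\le H(T|X,U)+H(Y_0|V)+H(\hat S|Y_0,V).$$

Hence $\rho(U)\le H(X_0|V)+H(Y_0|V)+\Sigma_S+\Sigma_T$, where

$$\Sigma_S=H(S|\hat S,Y_0,T,Z,U)+H(\hat S|S,Y_0,T,Z,U),$$

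$$\Sigma_T=H(T|\hat T,X_0,S,K,U)+H(\hat T|T,X_0,S,K,U).$$

Following the conditioning used in [3], let $W_j=(Y_0,T,Z,S^{j-1},\hat S_{j+1}^k,U)$. Expand the first term of $\Sigma_S$ in increasing order of $j$ and the second in decreasing order. Dropping conditioning gives

$$\Sigma_S\le\sum_j\big[H(S_j|\hat S_j,W_j)+H(\hat S_j|S_j,W_j)\big]. \tag{5}$$

Given $W_j$, the pair $(S_j,\hat S_j)$ has the form required by Lemma 4, with $q=q'_{j,Y_0}$. To see this, fix $(y_0,t,z,u)$. The weight of the remaining variables is proportional to

$$p(x_0)\,p(\hat t|t,x_0)\,\phi_u(x)\cdot\prod_iq'_{i,y_0}(\hat s_i-s_i)\cdot\chi_u(y),$$

where the last component of $x$ is determined by $s,t,z$. Now also fix $s^{j-1}$ and $\hat s_{j+1}^k$. Summing over $x_0,\hat t,s_{j+1}^k$ leaves a function of $s_j$. Summing over $\hat s^{j-1}$ leaves a function of $\hat s_j$.

When $j\notin J$, apply Lemma 4 to the $j$-th term of (5). When $j\in J$, its first entropy is zero, and its second is at most the conditional mean of $-\log q'_{j,Y_0}(\hat S_j-S_j)$. The overall mean of this logarithmic term is $\mathbb Eh'_j$. The argument for $\Sigma_T$ is symmetric, with $(X_0,S,K)$ in place of $(Y_0,T,Z)$. We obtain

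$$\Sigma_S\le\mathbb E\Big[\sum_jh'_j+\sum_{j\notin J}h'_j\Big],\qquad\Sigma_T\le\mathbb E\Big[\sum_jh_j+\sum_{j\in J}h_j\Big].$$

By (4),

$$\rho(U)\le\rho^*+H(X_0|V)+H(Y_0|V)+\mathbb E\Big[\Lambda_1+\sum_{j\in J}(\Lambda_{j+1}-\Lambda_j)\Big]. \tag{6}$$

**Step 3: Distance to the targets.** Let $\pi,\pi'$ be the conditional pmfs of $X_0,Y_0$ given $V$. The set $J$ is a function of $V$. By (C1), the sequence $\bar\Lambda_j=\mathbb E[\Lambda_j|V]$ is concave, so its positive increments sum to $\max_j\bar\Lambda_j-\bar\Lambda_1$. Also,

$$H(\pi)+H(\pi')+\bar\Lambda_j=-D(\pi\|\alpha_j)-D(\pi'\|\beta_j).$$

Therefore (6) gives

$$\rho(U)\le\rho^*-\mathbb E\,\Delta(\pi,\pi'),\qquad\Delta(\pi,\pi'):=\min_j\big[D(\pi\|\alpha_j)+D(\pi'\|\beta_j)\big]. \tag{7}$$

In particular, $R_{sum,t}(p_w)\ge R^*(w)$ for all $t$.

**Step 4: The posteriors form a splitting process.** The triple $(S,T,Z)$ is independent of $(X_0,Y_0)$. Given this triple, $(X_0,\hat T)$ and $(Y_0,\hat S)$ are independent, and they determine $X$ and $Y$ respectively. They remain independent after every message. So a message from one terminal does not change the posterior of the other terminal's pair.

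Map each pair of posteriors of $X_0,Y_0$ to $\mathbb R^m\times\mathbb R$ by discarding the bit of $X_0$ and inverting $\alpha$ and $\beta$. For each value of $(S,T,Z)$, this yields a splitting process of length $t$ that starts at $w$. Its endpoint lies in $\mathcal P$ whenever $\Delta=0$.

If $R_{sum,t}(p_w)=R^*(w)$, apply (7) to a maximizing protocol. Then $\Delta=0$ almost surely, so $w\in\mathcal H_t$.

If $w\notin\mathcal H$, take a continuous biconvex $\psi$ with $\psi\le0$ on $\mathcal P$ and $\psi(w)=2\delta>0$. Regard it as a function of $(\pi,\pi')$. The continuous function $\Delta$ is positive on the compact set $\{\psi\ge\delta\}$. Hence $\psi\le\delta+C\Delta$ for some constant $C>0$. Jensen's inequality along the process gives

$$2\delta\le\mathbb E\psi\le\delta+C\,\mathbb E\Delta.$$

Thus $R_{sum,\infty}(p_w)\ge R^*(w)+\delta/C$.

### C. Achievability

Take a splitting process in $\mathcal C$ that starts at $w$. A terminal can split a posterior $\pi$ into $\sum_i\lambda_i\pi_i$ by sending $i$ with probability $\lambda_i\pi_i(x)/\pi(x)$ when it holds $x$. So the process can be carried out, through $\alpha$ and $\beta$, by messages that depend only on the first component of $X_0$ or on $Y_0$.

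Suppose that the process ends at a point of $\mathcal P$. Then $A$ splits the posterior of the bit of $X_0$ equally between the two pmfs $\gamma_j$ attached to that point, whose average is $\mathrm{Ber}(\frac12)$. The posterior of $(X_0,Y_0)$ becomes $\alpha_j\otimes\beta_j$ for a public index $j$. If the process ends elsewhere, set $j=1$.

Next, $B$ sends $T_i$ for $i\ge j$. Then $A$ sends $(S_i,K_i)$ for $i<j$, and $K_i+S_iT_i$ for $i\ge j$. Now $B$ knows $f(X,Y)$.

Condition on the messages that precede these last two, and let $\pi,\pi'$ be the posteriors of $X_0,Y_0$. The law of the other variables given $(X_0,Y_0)$ is unchanged. Since $K_i$ is uniform, $K_i+S_iT_i$ reveals nothing about $S_i$. Under this conditioning,

$$H(X|Y,U)=H(\pi)+\mathbb E\Big[\sum_ih_i+\sum_{i\ge j}h'_i\Big],\qquad H(Y|X,U)=H(\pi')+\mathbb E\Big[\sum_ih'_i+\sum_{i<j}h_i\Big].$$

Averaging and using (4), we get

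$$\rho(U)=\rho^*-\mathbb E\big[D(\pi\|\alpha_j)+D(\pi'\|\beta_j)\big].$$

The divergences are bounded, and they vanish when the process ends in $\mathcal P$. So $R^*(w)$ is approached if $w$ is approachable, and is attained with finitely many messages if $w\in\mathcal H_t$. This completes the proof of Lemma 3. ∎

## V. Boolean functions and information complexity

For a Boolean function $g$ and a prior $\mu$, the information complexity $IC_\mu(g)$ is the infimum of $I(X;U|Y)+I(Y;U|X)$. The infimum is over finite protocols whose transcript determines $g$ on every input, including inputs of probability zero [7].

**Theorem 2.** *There is a total Boolean function $g$ for which $\mu\mapsto IC_\mu(g)$ is not single-letter. Given a rational prior $\mu$ and positive rationals $c,c'$, it is undecidable whether $IC_\mu(g)=c\log c'$. Given $\mu$, it is undecidable whether some protocol attains the infimum.*

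*Proof.* Give $B$ an additional input $z\in\mathbb F^k$, and let $g=1$ iff $z=f(x,y)$. Thus $g$ tests whether each of the $k$ points $(t_j,z_j)$ lies on the corresponding line held by $A$. Let $\mu_w$ be the law of $(X,(Y,Z))$, with $(X,Y)\sim p_w$ and $Z=f(X,Y)$. The cost of a protocol is

$$H(X|Y,Z)+H(Y|X)-\big[H(X|Y,Z,U)+H(Y|X,U)\big].$$

A transcript of positive probability corresponds to a rectangle on which $g=1$, so the conclusion of Step 1 holds. Steps 2–4 bound precisely the bracketed sum. They remain valid when $\chi_u$ also depends on $z$. Indeed, $Z$ is fixed in $\Sigma_S$ and in $V$, and in $\Sigma_T$ it is a function of $T$ and the fixed pair $(S,K)$.

For achievability, run the protocol of Section IV-C and let $B$ announce $g$. This last message is constant under $\mu_w$. Since $H(X|Y,Z)=H(X|Y)-k\log|\mathbb F|$, Lemma 3 holds for $IC$ with the bound $R^*(w)-k\log|\mathbb F|$. The proof of Theorem 1 now applies. ∎

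## VI. Extension to the rate-distortion problem

Theorem 1 uses correlated sources. With a distortion criterion, independent sources suffice. Let $B$ produce an output subject to a distortion measure $d_B(x,y,\cdot)$ with values in $\{0,1\}$, at distortion level zero. Fact 1 then holds with the entropy constraint replaced by the existence of a decoder of $(Y,U)$ with zero expected distortion [1, Sec. VII], [2].

**Theorem 3.** *There is one such distortion measure for which all three conclusions of Theorem 1 hold on product pmfs of full support.*

*Proof.* It suffices to prove Lemma 3 in this setting. Write $\mathcal P=\{(a^{(\ell)},v^{(\ell)})\}_{\ell=1}^L$, and let $\alpha,\beta$ be as in Section IV-A. Choose an integer $N$ and maps $g_\ell,g'_\ell$ on $\mathbb Z_N$ that send the uniform pmf to $\alpha(a^{(\ell)})$ and $\beta(v^{(\ell)})$. Choose a field $\mathbb F$ with at least $\max(3,LN)$ elements, and distinct elements $e_{\ell,r'}\in\mathbb F$ for $\ell\le L$ and $r'\in\mathbb Z_N$. Let

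$$X=(X_0,\xi,K_0,K_1),\qquad Y=(Y_0,\xi').$$

All components are independent. Here $X_0\sim\alpha(a)$ and $Y_0\sim\beta(v)$, while $\xi,\xi'$ are uniform on $\mathbb Z_N$ and $K_0,K_1$ are uniform on $\mathbb F$. An output $(\ell,r,r',c)$ has distortion zero iff

$$g_\ell(\xi+r)=X_0,\qquad g'_\ell(\xi'+r')=Y_0,\qquad K_0+e_{\ell,r'}K_1=c.$$

Put $R^*(w)=H(X)+H(Y)-\log(N^2|\mathbb F|)$.

Given a transcript, the posterior is a product pmf with support $\mathcal A\times\mathcal B$. If the decoder uses a single pair $(\ell,r')$ on $\mathcal B$, then $|\mathcal A|\le N|\mathbb F|$ and $|\mathcal B|\le N$. Otherwise $(K_0,K_1)$ is constant on $\mathcal A$, so $|\mathcal A|\le N$ and $|\mathcal B|\le2N$. Hence

$$\Delta:=\log(N^2|\mathbb F|)-H(X|U=u)-H(Y|U=u)\ge0.$$

If $\Delta=0$, then the first case holds and the posteriors are uniform on sets of the maximal sizes. In that case $X_0\sim\alpha(a^{(\ell)})$ and $Y_0\sim\beta(v^{(\ell)})$. The product pmfs that admit a zero-distortion decoder form a compact set, on which $\Delta$ is continuous. So the argument of Step 4 applies to the posteriors of $X_0,Y_0$ given $U^i$.

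For achievability, carry out the splitting process. Let $\ell$ be the index of its endpoint, or $1$ if it ends outside $\mathcal P$. The terminals announce $r$ and $r'$, each uniform among the values satisfying its constraint. Then $A$ announces $c$. When the process ends in $\mathcal P$, the resulting posteriors are uniform on sets of sizes $N|\mathbb F|$ and $N$, so $\Delta=0$. Otherwise $\Delta$ is bounded. ∎

## VII. Concluding remarks

Every finite-message sum-rate is single-letter, and for Boolean functions the information complexity can be approximated to any accuracy. We have shown that, even so, the limit has no finite formula and the basic exact questions about it are undecidable. The only property of single-letter formulas that we used is Fact 2. Theorem 1(i) therefore also excludes every larger class of formulas with that property, that is, every o-minimal expansion of the real exponential field.

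Several questions remain. Our alphabets are very large, and we do not know whether the limit is always single-letter for binary sources, as it is for AND. We have not proved Theorem 1 for lossless computation with independent sources. We also do not know whether it is decidable, for a given pmf, that one message is already optimal.

## Appendix A: Proof of Lemma 1

We first allow any number of rational matrices, and rational polyhedral cones $E\subseteq G$ with $M_iE\subseteq E$ in place of polytopes.

**Family (i).** Take the single matrix $\mathrm{diag}(1,2,4)$, with $G=\{2z_1-3z_2+z_3\ge0\}$ and $E=\{0\}$. The vector $(1,\theta,\theta^2)$ is safe iff $(2^n\theta-1)(2^n\theta-2)\ge0$ for all $n\ge0$. For $0<\theta\le1$, this holds iff $\theta$ is a power of $1/2$.

For the other families we use the standard reduction to Post's correspondence problem.

**Fact 3** ([19, Sec. 8.5]; see also [20]). *There are two fixed finite lists of pairs $(g_i,h_i)$ of nonempty words, and a computable map from machines $e$ to initial pairs $(g_0,h_0)$, such that:*

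*(a) Over the first list, $g_0g_{i_1}\cdots g_{i_n}=h_0h_{i_1}\cdots h_{i_n}$ has a solution iff $e$ halts.*

*(b) Over the second list, the equation of infinite words $g_0g_{i_1}g_{i_2}\cdots=h_0h_{i_1}h_{i_2}\cdots$ has a solution iff $e$ does not halt.*

The first list is that of [19] for a universal machine that stops only by accepting. The second omits the pairs that consume the accepting state. A match must then spell out the successive configurations, and it can be continued exactly as long as the machine runs.

Identify the letters with digits in $\{1,\ldots,N-2\}$ in a base $N\ge6$. Let $[g]$ be the number $0.g$ in this base. To a pair of words $(g,h)$ attach

$$\delta=[g]-[h],\qquad s=N^{-|g|},\qquad s'=N^{-|h|}.$$

Appending $(g_i,h_i)$ acts linearly:

$$(\delta,s,s')\mapsto\big(\delta+[g_i]s-[h_i]s',\ N^{-|g_i|}s,\ N^{-|h_i|}s'\big).$$

It therefore acts by a rational matrix $M_i$ on $z=(\delta^2,\delta s,\delta s',s^2,ss',s'^2)$. The initial vector is the one attached to $(g_0,h_0)$. It lies in $[-1,1]^6$.

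**Family (ii).** Use the first list. If $g\ne h$, their expansions first differ at a position at most $|g|+1$. The digit $N-1$ is unused, so $|\delta|\ge s/N^2$. If $g=h$, then $\delta=0<s$. Take $G=\{N^4z_1\ge z_4\}$ and $E=\{0\}$. The initial vector is safe iff there is no solution in (a).

**Family (iii).** Use the second list and $G=\mathbb R^6$. Write $z=(z_1,\bar z)$, and let $\|\cdot\|$ be the maximum norm. On all of $\mathbb R^6$, each $M_i$ changes $z_1$ by at most $8\|\bar z\|$ and multiplies $\|\bar z\|$ by at most $3/N\le1/2$. So the cone $E=\{z_1\ge20\|\bar z\|\}$ is invariant.

Suppose that a vector attached to a pair of words lies in $E$. Then $z_1\ge4\|\bar z\|>0$ holds along every continuation, with $\bar z$ taken at the starting vector. Along an infinite solution, $z_1=\delta^2\to0$. So such a solution never enters $E$.

Conversely, suppose that there is no infinite solution. The limit of $\delta$ is then a continuous, nowhere zero function on the compact space of infinite index sequences. The convergence is uniform, and $\bar z\to0$ uniformly. Hence the initial vector is $n$-absorbed for large $n$.

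**Reduction to one system.** In each family, repeat matrices until there are $2^r$ of them, with $r\ge1$, and index them by $\{1,2\}^r$. Take one copy of the space for each word $\omega$ of length less than $r$. Let the letter $i$ move block $\omega$ to block $\omega i$ if $|\omega|<r-1$. If $|\omega|=r-1$, let it apply $M_{\omega i}$ and add the result to the block of the empty word. Impose the cones blockwise, and place the initial vector in the block of the empty word. This leaves two matrices, and it preserves invariance, safety and eventual absorption.

Take the direct sum of the three resulting systems, padding initial vectors with zeros. Multiply both matrices by a small positive rational so that they preserve the cube $[-1,1]^d$. This does not affect membership in cones. Finally, intersect both cones with the cube. ∎

## Appendix B: Proof of Lemma 2

Let $m=3d+2$, and write $a=(\sigma,c_1,\tau_1,c_2,\tau_2)$ with $\sigma,\tau_i\in\mathbb R^d$ and $c_i\in\mathbb R$. Define

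$$[\sigma,c,\tau;v]_1=(\sigma,c,\tau,0,0;\,v),\qquad[\sigma,c,\tau;v]_2=(\sigma,0,0,c,\tau;\,-v),$$

and $w(z)=(z,0,0,0,0;0)$. We may assume that $M_iG\subseteq[-1,1]^d$. Indeed, replacing $G$ by $G\cap M_1^{-1}G\cap M_2^{-1}G$, with $M_i^{-1}$ denoting preimage, keeps $E\subseteq G$ and leaves the safe vectors unchanged.

Let $\mathcal P$ consist of the points $w(z)$, for vertices $z$ of $E$, together with

$$P_i^1(z)=[2z,-1,-M_iz;1]_i,\qquad P_i^2(z)=[0,1,z;2]_i,\qquad P_i^3(z)=[-z,2,2z;0]_i$$

for $i=1,2$ and vertices $z$ of $G$.

### A. Proof of part (i)

With $z'=M_iz$, the terminals can make the following moves, starting with $B$ and alternating:

$$\begin{aligned}
w(z)&=\tfrac12[z,0,0;1]_1+\tfrac12[z,0,0;1]_2,\\
[z,0,0;1]_i&=\tfrac12P_i^1(z)+\tfrac12[0,1,z';1]_i,\\
[0,1,z';1]_i&=\tfrac12P_i^2(z')+\tfrac12[0,1,z';0]_i,\\
[0,1,z';0]_i&=\tfrac12P_i^3(z')+\tfrac12w(z').
\end{aligned}$$

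If $z$ is safe, then $z,z'\in G$. So $A$ can split each point $P_i^j(\cdot)$ reached here into points of $\mathcal P$. After $n$ cycles, the process has probability $8^{-n}$ of being at one of the points $w(M_\omega z)$ with $|\omega|=n$. Otherwise it has ended in $\mathcal P$. If $z$ is $n$-absorbed, $A$ can also split those remaining points into points of $\mathcal P$.

### B. Confinement to four faces

A product of a nonnegative convex function of $a$ and a nonnegative convex function of $v$ is biconvex. If it vanishes on $\mathcal P$, it vanishes on $\mathcal H$. Apply this to

$$(v-1)_+|c_1-1|,\qquad v_+\big((c_1-1)_++|c_2|\big),\qquad(1-v)_+(\|\tau_1\|-c_1)_+,$$

where $\|\cdot\|$ is the maximum norm. On $\mathcal H$ we obtain

$$v>1\Rightarrow c_1=1;\qquad v>0\Rightarrow c_1\le1,\ c_2=0;\qquad v<1\Rightarrow\|\tau_1\|\le c_1. \tag{8}$$

The mirror statements also hold, with the indices exchanged and $v$ negated. In particular, $c_1\ne0$ implies $v\ge0$, and $|v|<1$ implies $c_1,c_2\ge0$.

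Consider the following faces, with the indicated *ends*. The last two columns give an open set $O$ and an affine function $\varphi$ for each face.

| Face | Ends | $O$ | $\varphi$ |
|---|---|---|---|
| $\Gamma_0$: $c_1=c_2=0$, $-1\le v\le1$ | $v=\pm1$ | $-1<v<1$ | $-c_1-c_2$ |
| $\Gamma_1$: $v=1$, $c_1\le1$ | $c_1=1$ | $c_1<1$, $v>\frac12$ | $v-1$ |
| $\Gamma_2$: $c_1=1$, $c_2=0$, $v\ge0$ | $v=0$ | $v>0$ | $c_1-1$ |
| $\Gamma_3$: $v=0$, $c_2=0$, $c_1\ge0$ | $c_1=0$ | $c_1>0$, $v<\frac12$ | $-v-c_2$ |

**Claim.** *Let $(\mathcal H',\mathcal H'')$ be $(\mathcal H,\mathcal H)$ or $(\mathcal H_t,\mathcal H_{t-1})$, and let $\Gamma$ be one of these faces. Suppose that a biaffine $g$ is nonpositive on $\Gamma\cap\mathcal P$ and at the ends of $\Gamma$ that lie in $\mathcal H''$. Then $g\le0$ at every point of $\Gamma\cap\mathcal H'$ that is not an end.*

*Proof for $(\mathcal H_t,\mathcal H_{t-1})$.* Every node of a process ending in $\mathcal P$ lies in $\mathcal H$. By (8) and its mirror image, a move within $\mathcal H$ from a non-end point of $\Gamma$ stays in $\Gamma$:

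- On $\Gamma_0$, a move of $B$ keeps $|v|\le1$. A move of $A$ gives $c_1,c_2\ge0$ with mean zero.
- On $\Gamma_1$, a move of $A$ keeps $c_1\le1$. A move of $B$ gives $v\le1$ with mean one.
- On $\Gamma_2$, a move of $B$ keeps $v\ge0$. A move of $A$ gives $c_2=0$, and $c_1\le1$ with mean one.
- On $\Gamma_3$, a move of $A$ gives $c_1,c_2\ge0$, with $c_2$ of mean zero. A move of $B$ gives $v\ge0$ with mean zero.

Stop the process when it first reaches an end. It stops in $\Gamma\cap\mathcal P$ or at an end lying in $\mathcal H_{t-1}$. Since $g$ is a martingale along the process, the claim follows.

*Proof for $(\mathcal H,\mathcal H)$.* Let $F$ be the closure of $\mathcal H\cap O$. By (8) and its mirror image, $\varphi\le0$ on $F$. The set $F\cap\{\varphi=0\}$ lies in $\Gamma$ and contains all non-end points of $\Gamma\cap\mathcal H$. Its points on $\partial O$ are ends.

Fix $\epsilon>0$. By compactness, for large $C$ the biaffine function $g'=g-\epsilon+C\varphi$ is negative on $F\cap(\mathcal P\cup\partial O)$. We show that $g'\le0$ on $F$. Letting $\epsilon\to0$ then proves the claim.

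Suppose that $g'(w)>0$ for some $w\in F$. The compact set $F\cap\{g'\ge0\}$ lies in $O\setminus\mathcal P$. Surround it by a bounded open set $O'$ whose closure also lies in $O\setminus\mathcal P$. Then the compact set $\partial O'\cap\{g'\ge0\}$ misses $\mathcal H$.

By the definition of $\mathcal H$, some finite sum $\Phi$ of functions $(\psi-\max_{\mathcal P}\psi)_+$ is positive on this last set. After scaling, $\Phi>g'$ on all of $\partial O'$. Define $\Psi=\max(g',\Phi)$ on $O'$ and $\Psi=\Phi$ elsewhere. Near $\partial O'$ we have $\Psi=\Phi$, so $\Psi$ is continuous and biconvex. It vanishes on $\mathcal P$ and is positive at $w\in\mathcal H$, a contradiction. ∎

### C. Proof of parts (ii) and (iii)

Let $\mathcal K$ be a closed convex set containing $E$ and every $z$ with $w(z)\in\mathcal H''$. We show that

$$w(z)\in\mathcal H'\ \Longrightarrow\ z\in G\ \text{ and }\ M_1z,M_2z\in\mathcal K. \tag{9}$$

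By symmetry it suffices to treat $M_1$. Let $\lambda\cdot z\le h$ be any inequality valid on $\mathcal K$, and $\lambda'\cdot z\le h'$ any inequality valid on $G$. We apply the Claim to the faces in turn. Since $\mathcal H''\subseteq\mathcal H'$, each conclusion supplies the hypothesis at the ends of the next face.

1. On $\Gamma_3$, use $g=\lambda\cdot(2\sigma+\tau_1)-(2-c_1)h$. It vanishes at the points $P_1^3$. By (8) and its mirror image, an end in $\mathcal H''$ has the form $w(\sigma)$, so $g\le0$ there. Hence $\lambda\cdot(2\sigma+\tau_1)\le h$ at the ends of $\Gamma_2$ in $\mathcal H'$.

2. On $\Gamma_2$, use $g=(2-v)(\lambda\cdot(2\sigma+\tau_1)-h)$, and also $g=\pm v\sigma_r$ for each coordinate $r$. These vanish at the points $P_1^2$. Hence $\sigma=0$ and $\lambda\cdot\tau_1\le h$ at the ends of $\Gamma_1$ in $\mathcal H'$.

3. On $\Gamma_1$, use $g=\lambda\cdot(M_1\sigma+2\tau_1)-(1+c_1)h$ and $g=\lambda'\cdot\sigma-(1-c_1)h'$. Both are nonpositive at the points $P_1^1$. Hence $\lambda\cdot(M_1\sigma+2\tau_1)\le h$ and $\lambda'\cdot\sigma\le h'$ at the ends of $\Gamma_0$ in $\mathcal H'$ with $v=1$.

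4. On $\Gamma_0$, use $g=(1+v)(\lambda\cdot(M_1\sigma+2\tau_1)-h)$ and $g=(1+v)(\lambda'\cdot\sigma-h')$. Both vanish at $v=-1$. Both are nonpositive on $\Gamma_0\cap\mathcal P$, because $E\subseteq G$ and $M_1E\subseteq E\subseteq\mathcal K$. At $w(z)$ they give $\lambda\cdot M_1z\le h$ and $\lambda'\cdot z\le h'$.

This proves (9).

For part (ii), let $\mathcal K$ be the closed convex hull of $\{z:w(z)\in\mathcal H\}$, which contains $E$. By (9), $\mathcal K\subseteq G$ and $M_i\mathcal K\subseteq\mathcal K$. So every vector in $\mathcal K$ is safe.

For part (iii), use induction on $t$. The case $t=0$ holds by the definition of $\mathcal P$. For the inductive step, apply (9) with $\mathcal K$ equal to the set of $(t-1)$-absorbed vectors, which is closed and convex and contains $E$. ∎

## Appendix C: Proof of Lemma 4

Use natural logarithms, and let $\epsilon=1/20$. Write $\|\cdot\|_1$ for the mean absolute value under the uniform pmf on $\mathbb Z_Q$. Normalize so that $\|F\|_1=\|F'\|_1=1$.

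Let $p(s,\hat s)=q(\hat s-s)/Q$, and let $\nu\propto pFF'$ be the given pmf. Put $g=-\ln q(\hat s-s)$. Let $D_1$ and $D_2$ be the conditional divergences of $\nu$ from $p$, for $S$ given $\hat S$ and for $\hat S$ given $S$. Then

$$H(S|\hat S)+H(\hat S|S)=2\,\mathbb E_\nu g-D_1-D_2.$$

With $\bar g=g-H(q)$, it therefore suffices to prove that $\mathbb E_\nu\bar g\le D_1+D_2$.

We have $|\bar g|\le2\epsilon$. Under $p$, the function $\bar g$ has conditional mean zero given either variable. Since $e^{-\epsilon}\le Q^2p\le e^\epsilon$,

$$\mathbb E_\nu\bar g=\frac{\mathbb E_p[\bar g\,(F-1)(F'-1)]}{\mathbb E_p[FF']}\le2\epsilon e^{2\epsilon}\,\|F-1\|_1\|F'-1\|_1.$$

Fix $\hat s$ in the support of $\nu$, and let $\bar F=\mathbb E_p[F|\hat s]\le e^\epsilon$. Then

$$\sum_s\big|\nu(s|\hat s)-p(s|\hat s)\big|=\frac{\mathbb E_p\big[\,|F-\bar F|\ \big|\ \hat s\,\big]}{\bar F}\ge e^{-2\epsilon}\|F-\bar F\|_1\ge\tfrac12e^{-2\epsilon}\|F-1\|_1.$$

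The last step uses $|1-\bar F|\le\|F-\bar F\|_1$. Pinsker's inequality gives $D_1\ge\frac18e^{-4\epsilon}\|F-1\|_1^2$, and likewise $D_2\ge\frac18e^{-4\epsilon}\|F'-1\|_1^2$. Hence

$$D_1+D_2\ge\tfrac14e^{-4\epsilon}\|F-1\|_1\|F'-1\|_1.$$

Since $8\epsilon e^{6\epsilon}<1$, the lemma follows. ∎
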